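\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Dec}{\texttt{Decode}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\lcm}{lcm}

\title{Learning Juntas and Decision Trees under Almost Every Bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
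A basic model of learning with irrelevant features asks for an arbitrary Boolean function of $k$ out of $n$ variables, given random labeled examples.
Suppose that the variables are independent with a common bias $p$.
For $k=\log n$, known algorithms take time $n^{\Theta(k)}$, unless the distribution is perturbed after the target is chosen or many different biases are available.
In this paper, we show that one fixed bias can be enough, and that the arithmetic of $p$ decides when.
For almost every $p$, all Boolean functions of degree at most $k$, including all $k$-juntas and all decision trees of depth $k$, are exactly learnable in time $\poly(n)\,2^{O(k\sqrt{\log n})}$.
The explicit bias $p=1/\pi$ costs only an additional factor $\log\log n$ in the exponent.
The method uses lattice reduction to recover, from one bias, the exact means of low-degree statistics under all other biases.
We prove a matching statistical query lower bound for almost every $p$.
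We further establish a dichotomy: given finitely many biases, $\log n$-juntas are learnable by statistical queries at cost $n^{o(\log n)}$ if and only if one of the biases is transcendental.
\end{abstract}

\section{Introduction}

A response often depends on only a few of the recorded predictors, and it may depend on them through interactions that no single predictor reveals.
The junta problem \cite{BL97} isolates this difficulty.
The response is an unknown Boolean function of $k$ out of $n$ binary predictors, and the learner sees independent labeled examples.
Exhaustive search takes time about $n^k$.
Whether the exponent can be made $o(k)$ is a central question of computational learning theory, and it must be answered before decision trees can be learned efficiently.

The parity of $k$ bits illustrates the role of the predictor distribution.
If the bits are uniform, any $k-1$ of them are independent of the response.
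If each bit equals one with probability $p\neq1/2$, every relevant bit is correlated with the response.
Other biases, however, have hard targets of their own.
For $p=1-1/\sqrt2$, the function $x_1\vee x_2$ is a fair coin, so the parity of $k/2$ disjoint copies of it is independent of any set of fewer than $k/2$ predictors.

It is therefore natural to ask whether some fixed bias is good for \emph{all} targets at once, and if so, which biases are good and how fast learning can be.

\subsection{Related work}

Under the uniform distribution, Mossel, O'Donnell and Servedio \cite{MOS04} reduced the running time to roughly $n^{0.7k}$, and Valiant \cite{Val15} to roughly $n^{0.6k}$.
Decision trees of depth $k$ are learnable in time $n^{O(k)}$ under any distribution \cite{EH89}.
Exponents $o(k)$ are known for subclasses such as symmetric juntas \cite{KMM05}.
On the negative side, statistical query algorithms \cite{Kea98} need cost $n^{\Omega(k)}$ under the uniform distribution \cite{BFJKMR94}, and distribution-free learning is hard under subexponential LWE assumptions \cite{Var26}.

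A second line of work randomizes the distribution.
It was observed in \cite{MOS04} that, outside a null set of product distributions, a junta is correlated with each of its relevant variables.
Quantitative versions give time $\poly(n,2^k)$ for randomly perturbed product distributions \cite{KT08,KST09} and for juntas under randomly perturbed Markov random fields \cite{CK25}; see also \cite{HRBRP09}.
In these results the target is fixed first and the perturbation is drawn afterwards.
They do not provide one distribution that works for every target.

The closest work is that of Arpe and Mossel \cite{AM08}, who treat worst-case targets by using several environments.
With examples from $E$ biases separated by $\gamma$, they learn every $k$-junta in time $n^{k/E}\poly(n,2^k,\gamma^{-k})$.
For a single bias, they point out that no explicit distribution was known to admit time $t(k)\poly(n)$.
They prove that, for each $k$, all but finitely many biases admit such a bound with an unspecified $t$.
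Their exceptional biases are algebraic, so a transcendence measure can be inserted into their argument.
The resulting $t(k)$ is at least $2^{\Omega(k^2)}$, which gives no gain in the order of the exponent at $k=\log n$.
To our knowledge, no fixed bias $p\in(0,1)$ was known under which all $\log n$-juntas are learnable in time $n^{o(\log n)}$.

\subsection{Our approach: virtual environments}

The response mechanism does not change with the bias, and the mean response is a polynomial in the bias.
Arpe and Mossel exploit the fact that this polynomial has few roots, so it cannot be flat in many environments.
We exploit the fact that it has small \emph{integer} coefficients.
If an integer polynomial vanishes at an algebraic number, it also vanishes at every conjugate.
One algebraic bias of high degree therefore acts like many environments.
A quantitative form of this observation shows that an integer polynomial of small size cannot be too small near a typical real number.
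Noisy local information at one bias then determines the polynomial exactly, and lattice reduction computes it.
The learner thus obtains exact means in environments that it has never sampled.
By examining biases close to zero, it can read off the monomials of the target one at a time.

This yields three main results.
First, for every $p$ outside a set of Hausdorff dimension zero, all Boolean functions of degree at most $k$ are learnable in time $\poly(n)\,2^{O(k\sqrt{\log n})}$.
In particular, $\log n$-juntas and decision trees of depth $O(\log n)$ are learnable in time $n^{O(\sqrt{\log n})}$.
Second, for the same biases, this exponent is optimal up to a constant factor among statistical query algorithms.
Third, every transcendental bias gives exponent $o(k)$, whereas every finite family of algebraic biases forces statistical query cost $n^{\Omega(k)}$.
We also show that the exponent $k/E$ of \cite{AM08} is optimal up to a constant factor in this model.

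Several of our tools are classical.
The link between derivatives of the mean and biased Fourier coefficients is taken from \cite{AM08}.
Controlling clusters of roots through the discriminant is standard in transcendence theory \cite{Mah64}, and the quadratic Diophantine condition below corresponds to Nesterenko's order function for almost all numbers \cite{Nes74}.
Lattice reduction has been used to recover integer structure from high-precision data in \cite{KLL88,GZ18}, and building a polynomial from minimal counterexamples is familiar from query learning \cite{SS96}.
The lower bounds use the variance argument of \cite{BFJKMR94,Szo09}, von Neumann's extractor \cite{vN51}, and linear resilient functions \cite{CGHFRS85,BBR88}.

\subsection{Organization}

Section~\ref{sec:setup} defines bias profiles and quantifies how well they are identified from one environment.
Section~\ref{sec:method} presents the learning algorithm.
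Section~\ref{sec:theory} gives its running time and the matching lower bound.
Section~\ref{sec:multi} treats several environments and proves the dichotomy.
Section~\ref{sec:discussion} discusses what remains open.
All proofs are in the supplementary materials that follow.

\section{Problem Setup}
\label{sec:setup}

\subsection{Learning from a biased environment}

Logarithms are natural.
For $p\in(0,1)$, let $\mu_p$ be the law on $\{0,1\}^n$ with independent Bernoulli$(p)$ coordinates, and let $\Ex_p$ be its expectation.
Every $g:\{0,1\}^n\to\mathbb R$ has a unique multilinear expansion $g=\sum_S g_Sx^S$, where $x^S=\prod_{i\in S}x_i$.
For any polynomial, $\|\cdot\|_1$ denotes the sum of the absolute values of its coefficients.

For $1\le k\le n$, let $\F_{n,k}$ be the class of functions $f:\{0,1\}^n\to\{0,1\}$ whose expansion has degree at most $k$.
It contains all $k$-juntas and all decision trees of depth $k$.
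The learner receives independent examples $(x,y)$ with $x\sim\mu_p$ and $y=f(x)$, and must output the expansion of $f$.
The bias is unknown, apart from a bound $p\in[b,1-b]$ with $b\in(0,1/2]$.
The target may depend arbitrarily on $p$.

\begin{definition}[Bias profile]
The bias profile of $g:\{0,1\}^n\to\mathbb R$ is the polynomial
\begin{equation}
\label{eq:profile}
\Phi_g(z)=\sum_{x}g(x)\,z^{|x|}(1-z)^{n-|x|}=\sum_S g_S\,z^{|S|},
\end{equation}
where $|x|$ is the Hamming weight. Thus $\Phi_g(q)=\Ex_q\,g$ for $q\in(0,1)$.
\end{definition}

One environment provides the derivatives of a profile at one point.
For $q\in(0,1)$, let $e_{q,j}(x)$ be the $j$th elementary symmetric polynomial in $(x_1-q)/n,\dots,(x_n-q)/n$, and for a polynomial $\psi$ put
\[
t_{q,j}(\psi)=\rho_q^{\,j}\,\frac{\psi^{(j)}(q)}{j!},\qquad \rho_q=\frac{q(1-q)}{n}.
\]
The likelihood ratio of $\mu_{q+\rho_q\zeta}$ to $\mu_q$ is $\prod_i\{1+\zeta(x_i-q)/n\}$.
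Comparing coefficients of $\zeta^j$ gives the following form of \cite[Theorem~5]{AM08}:
\begin{equation}
\label{eq:score}
t_{q,j}(\Phi_g)=\Ex_q\,[\,g\,e_{q,j}\,],\qquad |e_{q,j}|\le\binom nj n^{-j}\le1 .
\end{equation}

Our lower bounds concern \emph{statistical query} (SQ) learners \cite{Kea98}.
Such a learner may have access to biases $p_1,\dots,p_E$.
It submits an index $e$, a function $\varphi:\{0,1\}^n\times\{0,1\}\to[-1,1]$ and a tolerance $\tau$, and receives an arbitrary number within $\tau$ of $\Ex_{p_e}\varphi(x,f(x))$.
It has \emph{cost} $Q$ if it makes at most $Q$ queries, each of tolerance at least $1/Q$.
We say that it \emph{learns $k$-juntas} if, for every $k$-junta and all valid answers, with probability at least $2/3$ it outputs a Boolean hypothesis of error at most $1/8$ under $\mu_{p_1}$.
In the lower bounds the learner knows the biases and has unlimited computing time.

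\subsection{Identifiability of bias profiles}

By Eq.\eqref{eq:score}, samples reveal a profile only on a disc of radius about $1/n$ around $p$.
Two profiles can be told apart if their difference is not too small on that disc.

For a nonzero $\psi=a\prod_{i=1}^m(z-\alpha_i)\in\Z[z]$, let $M(\psi)=|a|\prod_i\max(1,|\alpha_i|)$ be its Mahler measure, and define its \emph{size} as
\[
s(\psi)=\deg\psi+\log M(\psi).
\]
Size is nonnegative and additive over products.
The standard inequalities $M(\psi)\le\|\psi\|_1\le2^{m}M(\psi)$ give
\begin{equation}
\label{eq:size}
\log\|\psi\|_1\le s(\psi)\le\deg\psi+\log\|\psi\|_1 .
\end{equation}
The size $s(\alpha)\ge1$ of a complex algebraic number is the size of its minimal polynomial over $\Z$.
Only finitely many algebraic numbers have size below a given bound.

\begin{definition}[Approximation index]
For $p\in(0,1)$ and $u,U\ge0$, let
\[
\sigma_p(u)=\min\{s(\alpha):\alpha\text{ algebraic},\ |\alpha-p|\le e^{-u}\},
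\qquad
\Lambda_p(U)=2\sqrt U+\int_0^U\frac{du}{\sigma_p(u)} .
\]
\end{definition}

\begin{proposition}[Separation of integer polynomials]
\label{prop:sep}
For every $p\in(0,1)$, $U>0$ and nonzero $\psi\in\Z[z]$,
\[
\max_{|z-p|=e^{-U}}|\psi(z)|\ \ge\ \exp\{-s(\psi)\,\Lambda_p(U)\}.
\]
\end{proposition}

A bound that ignores arithmetic would have $U$ in place of $\Lambda_p(U)$, which for $U\approx\log n$ leads to the usual $n^{\Theta(k)}$.
Proposition~\ref{prop:sep} improves on this when $p$ is far from algebraic numbers of small size.

\begin{assumption}
\label{assump:dio}
For some constant $A\ge1$, every algebraic number $\alpha$ satisfies $|p-\alpha|>\exp\{-A\,s(\alpha)^2\}$.
\end{assumption}

\begin{proposition}[Growth of the index]
\label{prop:index}
\leavevmode
\begin{enumerate}
\item[(a)] Under Assumption~\ref{assump:dio}, $\Lambda_p(U)\le4\sqrt{AU}$. The biases that violate Assumption~\ref{assump:dio} form a set of Hausdorff dimension zero.
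\item[(b)] If $p$ is transcendental, then $\Lambda_p(U)=o(U)$ as $U\to\infty$.
\item[(c)] If $p=1/\pi$, then $\Lambda_p(U)=O(\sqrt U\log U)$ as $U\to\infty$.
\item[(d)] If $|p'-p|\le e^{-U}$, then $\Lambda_{p'}(U)\le\Lambda_p(U)+1$.
\end{enumerate}
\end{proposition}

\section{Learning by Profile Decoding}
\label{sec:method}

\subsection{Lattice decoding of a profile}

Put $m=3k$ and $H=2^{8k}$.
The algorithm works at a level $\lambda\in\{1,2,\dots\}$, which is a guess for the index.
At level $\lambda$ it sets $\varepsilon=2^{-25k\lambda}$ and computes a rational estimate $q$ of the bias with
\begin{equation}
\label{eq:phat}
|q-p|\le\frac{b\,\varepsilon}{8Hn}.
\end{equation}

Given a statistic $G(x,y)$ with $|G|\le H$, the routine $\Dec(G)$ proceeds as follows.
For $0\le j\le m$, it uses fresh examples to compute $\hat t_j$ with
\begin{equation}
\label{eq:that}
\big|\hat t_j-\Ex_p[\,G(x,f(x))\,e_{q,j}(x)\,]\big|\le\varepsilon/2 .
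\end{equation}
It maps each integer polynomial $\psi=\sum_{i=0}^m\psi_iz^i$ to the vector
\[
v(\psi)=\Big(\frac{\psi_0}{H},\dots,\frac{\psi_m}{H},\ \frac{t_{q,0}(\psi)}{\varepsilon},\dots,\frac{t_{q,m}(\psi)}{\varepsilon}\Big).
\]
These vectors form a rational lattice of rank $m+1$.
The routine runs Babai's nearest plane algorithm with target $(0,\dots,0,\hat t_0/\varepsilon,\dots,\hat t_m/\varepsilon)$ and returns the corresponding polynomial.

\begin{proposition}[Exact decoding]
\label{prop:decode}
Suppose that $\lambda\ge\Lambda_p(\log(4n/b))$ and that Eq.\eqref{eq:phat}-\eqref{eq:that} hold.
If the profile $\Phi$ of $x\mapsto G(x,f(x))$ belongs to $\Z[z]$, with $\deg\Phi\le m$ and $\|\Phi\|_1\le H$, then $\Dec(G)=\Phi$.
\end{proposition}

\subsection{Reconstruction from profiles}

Let $h$ be the current hypothesis, and let $\ord$ denote the order of vanishing at $z=0$.
All terms in the first sum of Eq.\eqref{eq:profile} are nonnegative for the statistic $x^S(y-h)^2$.
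Hence the order of its profile is the smallest Hamming weight of a mistake of $h$ whose support contains $S$.
A mistake of minimal weight can therefore be found one coordinate at a time, and its support is a monomial missing from $h$.
Algorithm~\ref{alg:main} repeats this step.

\begin{algorithm}[htbp]
\caption{Learning by Profile Decoding}
\label{alg:main}
\begin{algorithmic}[1]
\Statex \hspace{-\algorithmicindent}\textbf{Input:} $n$, $k$, $b$, confidence $\delta$, and access to examples.
\Statex \hspace{-\algorithmicindent}\textbf{Output:} The multilinear expansion of $f$.
\For{$\lambda=1,2,\dots$}
\State Set $\delta_\lambda=2^{-\lambda-2}\delta$ and $h=0$, and compute $q$.
\While{$\Psi:=\Dec((y-h)^2)$ is nonzero}
\State Set $w=\ord\Psi$ and $S=\emptyset$.
\While{$|S|<w$}
\State Add to $S$ an index $i\notin S$ with $\ord\Dec(x^{S\cup\{i\}}(y-h)^2)=w$.
\EndWhile
\State Let $a$ be the coefficient of $z^w$ in $\Dec(x^S(y-h))$, and set $h=h+ax^S$.
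\EndWhile
\State \textbf{Return} $h$ if it agrees with $\lceil b^{-k}\log(1/\delta_\lambda)\rceil$ fresh examples.
\EndFor
\end{algorithmic}
\end{algorithm}

A level is abandoned if $w>k$, if no index $i$ is found, if $|a|>2^{k-1}$, or if $h$ would be updated more than $8^k$ times.
Sample sizes are chosen so that all estimates of level $\lambda$ are accurate with probability at least $1-\delta_\lambda$.

\section{Theoretical Guarantees}
\label{sec:theory}

\subsection{Running time}

Our first theorem holds for every bias.

\begin{theorem}[Exact learning]
\label{thm:main}
There is an absolute constant $C$ with the following property.
Let $p\in[b,1-b]$, $f\in\F_{n,k}$, $\delta\in(0,1/2]$ and $\Lambda=\Lambda_p(\log(4n/b))$.
With probability at least $1-\delta$, Algorithm~\ref{alg:main} outputs $f$ within time
\[
\big\{n\,b^{-k}\,2^{k\Lambda}\log(2/\delta)\big\}^{C}.
\]
It can also be run as an SQ learner of cost at most $(n\,b^{-k}2^{k\Lambda})^C$.
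\end{theorem}

Substituting Proposition~\ref{prop:index} gives the following rates. Here $p$, $b$ and $\delta$ are fixed, and the bounds are uniform in $k$.

\begin{theorem}[Rates under a fixed bias]
\label{thm:rates}
Under $\mu_p$, the class $\F_{n,k}$ is exactly learnable in time
\begin{enumerate}
\item[(a)] $\poly(n)\,2^{O(k\sqrt{\log n})}$ under Assumption~\ref{assump:dio}, and hence for almost every $p$;
\item[(b)] $\poly(n)\,n^{k\,\epsilon_p(n)}$ with $\epsilon_p(n)\to0$, for every transcendental $p$;
\item[(c)] $\poly(n)\,2^{O(k\sqrt{\log n}\,\log\log n)}$ for $p=1/\pi$.
\end{enumerate}
\end{theorem}

In Theorem~\ref{thm:rates}(a) the exceptional set does not depend on $n$, $k$ or $f$.
The time is polynomial for $k=O(\sqrt{\log n})$, and it is $n^{O(\sqrt{\log n})}$ for $k=O(\log n)$.
Part (c) gives an explicit distribution of the kind sought in \cite{AM08}, since its bound is also at most $2^{O(k^2\log^2(k+1))}\poly(n)$.

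\begin{remark}[Finite precision]
The guarantees do not rely on infinitely precise biases.
By Proposition~\ref{prop:index}(d) with $b=1/4$, the bound in (c) holds uniformly for all $p$ within $1/(16n)$ of $1/\pi$.
This includes rational biases with denominator $O(n)$.
\end{remark}

\subsection{Optimality among statistical query learners}

In view of the smoothed results, one might expect time $\poly(n,2^k)$ for a typical bias.
The next theorem rules this out for SQ learners when the target may depend on the bias.

\begin{theorem}[Lower bound for almost every bias]
\label{thm:lower}
Under Assumption~\ref{assump:dio}, there are $c>0$ and $n_0$, depending only on $p$, such that for $n\ge n_0$ and $c^{-1}\sqrt{\log n}\le k\le\sqrt n$, every SQ learner for $k$-juntas under $\mu_p$ has cost at least $2^{ck\sqrt{\log n}}$.
\end{theorem}

Together, Theorems~\ref{thm:main} and \ref{thm:lower} show that for almost every $p$ the SQ complexity is $2^{\Theta(k\sqrt{\log n})}$ throughout this range, both for $k$-juntas and for decision trees of depth $k$.
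The hard target is a parity of small blocks.
The key point is that $O(m)$ biased bits suffice to produce a coin that is fair up to error $e^{-m^2}$.

\section{Extension to Several Environments}
\label{sec:multi}

\subsection{A dichotomy for finite families}

We next show that transcendence is necessary in Theorem~\ref{thm:rates}(b), even if several biases are available.
A parity of fair coins is no longer sufficient, because an exactly fair coin need not exist.
For example, every event under $\mu_{1/3}$ has a probability with odd denominator.
We instead extract fair bits with a small probability of failure, and cancel the effect of failure exactly.

\begin{theorem}[Lower bound for algebraic biases]
\label{thm:alg}
Let $p_1,\dots,p_E\in(0,1)$ be algebraic.
There are $c>0$ and $n_0$, depending only on these biases, such that for $n\ge n_0$ and $c^{-1}\le k\le\sqrt n$, every SQ learner for $k$-juntas with access to all $E$ biases has cost at least $n^{ck}$.
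\end{theorem}

Combining Theorem~\ref{thm:alg} with Theorem~\ref{thm:main} and Proposition~\ref{prop:index}(b) gives a complete classification.

\begin{theorem}[Dichotomy]
\label{thm:dich}
Fix $p_1,\dots,p_E\in(0,1)$.
Then $\lceil\log n\rceil$-juntas have an SQ learner of cost $n^{o(\log n)}$ if and only if at least one $p_e$ is transcendental.
In that case they are also exactly learnable from random examples in time $n^{o(\log n)}$.
\end{theorem}

\subsection{The value of additional environments}

The constant in Theorem~\ref{thm:alg} depends on the biases.
Our last result describes its best possible dependence on $E$ for well-separated biases.

\begin{proposition}
\label{prop:tight}
For every $E\ge1$ there are $E$ biases in $[1/4,3/4]$, pairwise at distance at least $1/(3E)$, with the following property.
For $n$ larger than an absolute constant and $4E\le k\le\sqrt n$, every SQ learner for $k$-juntas with access to these biases has cost at least $n^{k/(56E)}$.
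\end{proposition}

Thus the exponent $k/E$ of \cite{AM08} can be improved by at most a constant factor for SQ learners.
For $k=\log n$, one typical bias gives the same order of exponent as $\sqrt{\log n}$ well-separated but adversarial biases.

\section{Discussion}
\label{sec:discussion}

We have shown that a single fixed biased distribution can break the $n^{\Theta(k)}$ barrier for all juntas and all shallow decision trees.
The reason is that integrality lets one environment stand in for all others.
In the SQ model, we have identified exactly which biases allow this and determined the order of the optimal exponent for almost all of them.

Several questions remain open.
First, the uniform distribution has an algebraic bias, and our results give no improvement there.
Our lower bounds do not exclude algorithms outside the SQ model.
Second, decoding requires a profile of low degree, so it does not cover deep decision trees of polynomial size or DNF formulas.
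Finally, if groups of coordinates have different biases, the profiles become multivariate, and the optimal exponent should depend on simultaneous approximation of the biases.

\clearpage
\section*{Supplementary Materials}
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theHsection}{S\arabic{section}}

\section{Proofs for Section~\ref{sec:setup}}

\subsection{Proof of Proposition~\ref{prop:sep}}

For $u>0$, let $N_\psi(u)$ count the roots $\alpha$ of $\psi$, with multiplicity, such that $|\alpha-p|\le e^{-u}$.
We claim that
\begin{equation}
\label{eq:count}
N_\psi(u)\le s(\psi)\Big\{\frac1{\sigma_p(u)}+\frac1{\sqrt u}\Big\}.
\end{equation}
Both sides are additive over products, so we may assume that $\psi$ is primitive and irreducible of degree $m\ge1$, and that $r=N_\psi(u)\ge1$.
Then $s(\psi)\ge\sigma_p(u)$, which proves the claim if $r=1$.

Suppose that $r\ge2$.
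The discriminant of $\psi$ is a nonzero integer of absolute value $|a|^{2m-2}\prod_{i\ne j}|\alpha_i-\alpha_j|$, where the product is over ordered pairs.
Each factor is at most $2\max(1,|\alpha_i|)\max(1,|\alpha_j|)$.
For the $r(r-1)$ pairs inside the disc, the factor is at most $e^{-u}$ times this bound.
Hence
\[
1\le2^{m(m-1)}M(\psi)^{2m-2}e^{-ur(r-1)} .
\]
It follows that $u(r-1)^2\le m^2+2m\log M(\psi)\le s(\psi)^2$.
So $r\le1+s(\psi)/\sqrt u$, and $1\le s(\psi)/\sigma_p(u)$ gives Eq.\eqref{eq:count}.

Now let $\psi$ be arbitrary, with leading coefficient $a$.
By Jensen's formula, the mean of $\log|\psi|$ over the circle $|z-p|=e^{-U}$ is
\begin{equation}
\label{eq:jensen}
\log|a|+\sum_i\log\max\{|\alpha_i-p|,e^{-U}\}\ \ge\ -\int_0^UN_\psi(u)\,du\ \ge\ -s(\psi)\Lambda_p(U).
\end{equation}
The maximum is at least the mean. \qed

\subsection{Proof of Proposition~\ref{prop:index}}

(a) If $|\alpha-p|\le e^{-u}$, then $u<As(\alpha)^2$.
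Thus $\sigma_p(u)\ge\sqrt{u/A}$ and $\Lambda_p(U)\le2(1+\sqrt A)\sqrt U\le4\sqrt{AU}$.

By Eq.\eqref{eq:size}, the number of algebraic $\alpha$ with $\lceil s(\alpha)\rceil=j$ is at most $j(2e^j+1)^{j+1}\le e^{5j^2}$.
Each of them has $s(\alpha)\ge j/2$.
For every $A$, the exceptional set is therefore covered by the union over $j\ge1$ of $e^{5j^2}$ intervals of length $2e^{-Aj^2/4}$.
For every $\gamma>0$, the sum $\sum_je^{5j^2}(2e^{-Aj^2/4})^\gamma$ tends to zero as $A\to\infty$.
Hence the Hausdorff dimension is zero.

(b) Only finitely many algebraic numbers have bounded size, and none equals $p$. So $\sigma_p(u)\to\infty$.

(c) We use \cite[Theorem~2]{NW96}: if $P\in\Z[z]$ is nonzero, $\deg P\le d$, $\|P\|_1\le L$ and $L\ge3$, then
\[
|P(\pi)|\ge\exp\{-2\cdot10^6\,d\,(\log L+d\log d)(1+\log d)\}.
\]
Let $u\ge1$ and $|\alpha-1/\pi|\le e^{-u}$.
Let $\psi$ be the minimal polynomial of $\alpha$, with degree $d$ and size $s$.
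Since $|\alpha|<1$, we have $|\psi(1/\pi)|\le d\|\psi\|_1e^{-u}\le se^{s-u}$.
The reversed polynomial $P(z)=z^d\psi(1/z)$ thus satisfies $|P(\pi)|\le\pi^sse^{s-u}$.
Applying the cited bound with $L=e^{s+1}$ gives $u\le C's^2(1+\log s)^2$ for an absolute constant $C'$.
Hence $\sigma_{1/\pi}(u)\ge c'\sqrt u/\log(u+2)$ for $u\ge1$ and an absolute $c'>0$. Integration gives the claim.

(d) If $1\le u\le U$ and $|\alpha-p'|\le e^{-u}$, then $|\alpha-p|\le2e^{-u}\le e^{-(u-1)}$.
So $\sigma_{p'}(u)\ge\sigma_p(u-1)$.
The range $u<1$ contributes at most $1$ to the integral. \qed

\section{Proofs of the Upper Bounds}

\subsection{Proof of Proposition~\ref{prop:decode}}

The total variation distance between $\mu_p$ and $\mu_q$ is at most $n|p-q|$, and $|Ge_{q,j}|\le H$.
By Eq.\eqref{eq:score}, \eqref{eq:phat} and \eqref{eq:that},
\[
|\hat t_j-t_{q,j}(\Phi)|\le\varepsilon/2+2Hn|p-q|\le\varepsilon .
\]
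So $v(\Phi)$ is within Euclidean distance $\sqrt{m+2}$ of the target.

For a rational lattice of rank $r$, Babai's algorithm \cite{Bab86,LLL82} runs in polynomial time and returns a lattice point whose distance to the target is at most $2^{r/2}$ times the minimum.
Let $\psi$ be the returned polynomial, and put $\Delta=\psi-\Phi$.
Since $v(\Delta)$ has $2m+2$ coordinates,
\[
\|v(\Delta)\|_1\le\sqrt{2m+2}\,\big(1+2^{(m+1)/2}\big)\sqrt{m+2}\le(3k+2)\,2^{3k/2+2}\le2^{6k}.
\]
Consequently
\begin{equation}
\label{eq:Delta}
\|\Delta\|_1\le2^{14k},\qquad\sum_{j=0}^m|t_{q,j}(\Delta)|\le2^{6k}\varepsilon\le2^{-19k\lambda}.
\end{equation}

Suppose that $\Delta\ne0$.
Then $s(\Delta)\le3k+14k\log2<13k$.
By Proposition~\ref{prop:sep}, some $z$ with $|z-p|=b/(4n)$ satisfies $|\Delta(z)|\ge e^{-13k\lambda}>2^{-19k\lambda}$.
On the other hand, $p(1-p)\ge b/2$ and $|q-p|\le b/(8n)$, so
\[
|z-q|\le\frac{3b}{8n}\le\frac{q(1-q)}{n}=\rho_q .
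\]
Taylor expansion at $q$ gives $|\Delta(z)|\le\sum_j|t_{q,j}(\Delta)|$, contradicting Eq.\eqref{eq:Delta}. \qed

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:rates}}

We first record a standard fact; see \cite{OD14}. Write $1_S$ for the indicator vector of $S$.

\begin{lemma}
\label{lem:sparse}
Every $f\in\F_{n,k}$ has at most $8^k$ nonzero coefficients $f_S$. They are integers of absolute value at most $2^{k-1}$.
\end{lemma}

\begin{proof}
The formula $f_S=\sum_{T\subseteq S}(-1)^{|S\setminus T|}f(1_T)$ gives integrality and the bound.
Substituting $x_i=(1+\chi_i)/2$ with $\chi_i=\pm1$ shows that all uniform Fourier coefficients of $f$ lie in $2^{-k}\Z$.
Their squares sum to at most one, so at most $4^k$ of them are nonzero.
Each character of degree at most $k$ expands into at most $2^k$ monomials $x^S$.
\end{proof}

\emph{Cost of one level.}
The abandonment rules ensure that $\deg h\le k$ and $\|h\|_1\le16^k/2$ at all times.
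Hence every statistic passed to $\Dec$ is bounded by $H$, for both values of $y$.
A level makes at most $(8^k+1)(kn+2)$ calls to $\Dec$.
By Hoeffding's inequality and a union bound, all its estimates can be made accurate with probability $1-\delta_\lambda$ using $\poly(n,1/b,2^{k\lambda},\log(1/\delta_\lambda))$ examples.
The values $e_{q,j}(x)$ are obtained by expanding a product of $n$ linear factors, and the lattice data have polynomial bit length.
Including the final test, level $\lambda$ takes time polynomial in $n$, $b^{-k}$, $2^{k\lambda}$ and $\log(2/\delta)$.

\emph{Correctness at level $\lambda=\lceil\Lambda\rceil$.}
Assume that all estimates at this level are accurate.
We show by induction that $h$ is a sum of distinct terms $f_Sx^S$ of $f$.
This holds initially.
If it holds at some stage, then $g=f-h$ has integer coefficients, $\deg g\le k$ and $\|g\|_1\le16^k$.
Reducing a product to multilinear form does not increase its degree or its $\ell_1$ norm.
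So for $|T|\le k$, the profiles of $x^Tg^2$ and $x^Tg$ satisfy the hypotheses of Proposition~\ref{prop:decode} and are decoded exactly.

By Eq.\eqref{eq:profile},
\[
\ord\Phi_{x^Tg^2}=\min\{|S|:S\supseteq T,\ g(1_S)\ne0\},
\]
with the convention that both sides are infinite if there is no such $S$.
In particular, $\Psi=0$ exactly when $g=0$.
Suppose that $g\neq0$.
Since $g(1_S)=\sum_{T\subseteq S}g_T$, the number $w=\ord\Psi$ is the least degree of a monomial of $g$, and so $w\le k$.
The inner loop keeps its current set inside some set of size $w$ at which $g$ is nonzero.
It can therefore always continue, and it ends with $|S|=w$ and $g(1_S)\ne0$.

Since $g$ has no monomial of degree below $w$, we have $g(1_S)=g_S$.
As $g$ consists of the terms of $f$ not yet in $h$, this nonzero number equals $f_S$.
By Eq.\eqref{eq:profile}, it is also the coefficient of $z^w$ in $\Phi_{x^Sg}$.
Thus the update adds a new term of $f$ to $h$.
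By Lemma~\ref{lem:sparse}, the level is never abandoned, and it ends with $h=f$.

\emph{Soundness of the final test.}
If $h\ne f$, fix a monomial of $f-h$ of maximal degree.
For every assignment of the other variables, the restriction of $f-h$ is a nonzero polynomial in at most $k$ variables.
Hence $\mu_p(h\ne f)\ge b^k$, and a wrong hypothesis passes the test at level $\lambda$ with probability at most $\delta_\lambda$.

The total failure probability is at most $\sum_\lambda\delta_\lambda+\delta_{\lceil\Lambda\rceil}\le\delta$.
Since $\Lambda\ge1$, summing the costs over $\lambda\le\lceil\Lambda\rceil$ gives the time bound.

Finally, $q$ and the $\hat t_j$ are estimates of means of bounded functions.
The final test can be replaced by a query for $\mu_p(h\ne f)$ with tolerance $b^k/3$, accepting if the answer is below $b^k/2$.
This gives the SQ bound and proves Theorem~\ref{thm:main}.
Theorem~\ref{thm:rates} follows from Proposition~\ref{prop:index}(a)-(c). \qed

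\section{Proofs of the Lower Bounds}

Under $\mu_p$ we use the orthonormal Fourier basis $\prod_{i\in S}(x_i-p)/\sqrt{p(1-p)}$.
The \emph{weight} of a function on a set of degrees is the sum of its squared Fourier coefficients of those degrees.

\subsection{A reduction to low-degree weight}

\begin{lemma}
\label{lem:sq}
Let $g:\{0,1\}^k\to\{0,1\}$ and let $d\ge0$ be an integer.
Suppose that under each $\mu_{p_e}$, the mean $\bar g_e$ of $g$ lies in $[1/4,3/4]$ and the weight of $g$ on degrees $1,\dots,d$ is at most $\eta^2$.
If
\[
Q\ge16,\qquad4\eta Q\le1,\qquad24Q^3\le(n/k)^{d+1},
\]
then no SQ learner of cost $Q$ learns $k$-juntas.
\end{lemma}

\begin{proof}
Let $f$ be $g$ placed on a uniformly random ordered set $I$ of $k$ coordinates.
Write a query in environment $e$ as $\varphi=\varphi_0(x)+y\varphi_1(x)$, so that $|\varphi_1|\le2$.
Its \emph{reference answer} is $\Ex_{p_e}\varphi_0+\bar g_e\Ex_{p_e}\varphi_1$, which does not depend on $I$.
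The true mean differs from it by $\Ex_{p_e}[\varphi_1(f-\bar g_e)]$.

Degrees $1,\dots,d$ contribute at most $2\eta\le1/(2Q)$ to this difference.
Let $X$ be the contribution of the higher degrees.
The variance of $f$ is at most $1/4$, so the Cauchy--Schwarz inequality gives
\[
X^2\le\frac14\sum_{S\subseteq I,\ |S|>d}\hat\varphi_1(S)^2 .
\]
A fixed set $S$ lies in $I$ with probability at most $(k/n)^{|S|}$.
Hence the mean of $X^2$ over $I$ is at most $(k/n)^{d+1}$.
By Markov's inequality, the reference answer is more than $1/Q$ from the truth with probability at most $4Q^2(k/n)^{d+1}$.

Let the oracle give the reference answer whenever it is valid, and the true mean otherwise.
Fix the learner's random choices and run it on reference answers.
This produces at most $Q$ queries and a hypothesis $h$, none of which depends on $I$.
Append the query $\mathbf 1\{h(x)\ne y\}$ in environment $1$.
Its reference answer is at least $\min(\bar g_1,1-\bar g_1)\ge1/4$.

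With probability at least $1-4(Q+1)Q^2(k/n)^{d+1}\ge2/3$, all these reference answers are within $1/Q$ of the truth.
The learner then outputs $h$, whose error is at least $1/4-1/16>1/8$.
Averaging over the learner's random choices shows that for some $I$ it succeeds with probability at most $1/3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Throughout this subsection Assumption~\ref{assump:dio} holds, and constants depend only on $p$.
Call $\psi\in\Z[z]$ \emph{$t$-small} if $\deg\psi\le t$ and $\|\psi\|_1\le e^t$.
The product of a $t$-small and a $t'$-small polynomial is $(t+t')$-small.

\begin{lemma}
\label{lem:inhom}
There is an integer $C_2\ge1$ such that for every integer $m\ge1$ and every $\xi\in[0,1]$, some $C_2m$-small polynomial $\psi$ satisfies $|\psi(p)-\xi|\le e^{-m^2-1}$.
\end{lemma}

\begin{proof}
\emph{Step 1: small values that are not too small.}
Let $\psi\in\Z[z]$ be nonconstant.
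Each root $\alpha$ has $s(\alpha)\le s(\psi)$, so $|\alpha-p|>e^{-U}$ with $U=As(\psi)^2$.
For this $U$ the left side of Eq.\eqref{eq:jensen} equals $\log|\psi(p)|$.
Proposition~\ref{prop:index}(a) then gives
\[
|\psi(p)|\ge\exp\{-4As(\psi)^2\}.
\]
This also holds for nonzero constants.

For an integer $j\ge1$, let $N=\lceil e^{2j}\rceil$.
There are more than $N^{j+1}$ polynomials of degree at most $j$ with coefficients in $\{0,\dots,N\}$, and their values at $p$ lie in $[0,(j+1)N]$.
Two of the values differ by at most $(j+1)N^{-j}\le e^{-j^2}$.
The difference $\psi_j$ of the two polynomials is nonzero and $4j$-small, and $s(\psi_j)\le5j$.
With $B=100A$, we obtain
\[
e^{-Bj^2}\le|\psi_j(p)|\le e^{-j^2}.
\]

\emph{Step 2: values at every scale.}
Let $C_1=32\sqrt B$.
We claim that for every $u\ge0$ there is a $C_1\sqrt u$-small polynomial $\chi_u$ with
\[
e^{-u}\le|\chi_u(p)|\le e^{B-u}.
\]
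We use induction on $\lfloor u\rfloor$.
If $u<B$, take $\chi_u=1$.
Otherwise let $j=\lfloor\sqrt{u/B}\rfloor$ and write $|\psi_j(p)|=e^{-v}$.
Then $\max\{1,u/(4B)\}\le v\le u$.
The polynomial $\chi_u=\psi_j\chi_{u-v}$ has the required value, and it is small enough because
\[
4j+C_1\sqrt{u-v}\le4\sqrt{u/B}+C_1\sqrt u\,\Big(1-\frac1{8B}\Big)=C_1\sqrt u .
\]

\emph{Step 3: greedy expansion.}
Let $J=m^2+\lceil B\rceil+1$ and $r_0=\xi$.
For $j=1,\dots,J$, let $c_j$ be an integer nearest to $r_{j-1}/\chi_j(p)$, and put $r_j=r_{j-1}-c_j\chi_j(p)$.
Then $|r_j|\le e^{B-j}$ for all $j\ge0$, and hence $|c_j|\le e^{B+2}$.
The polynomial $\psi=\sum_jc_j\chi_j$ satisfies $|\psi(p)-\xi|=|r_J|\le e^{-m^2-1}$.
Its degree is at most $C_1\sqrt J$, and $\|\psi\|_1\le Je^{B+2}e^{C_1\sqrt J}$.
Since $J\le(B+3)m^2$, it is $C_2m$-small for a suitable $C_2$.
\end{proof}

\begin{lemma}[An almost fair coin]
\label{lem:coin}
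There is an integer $C_4$ such that for every integer $m\ge1$, some $\gamma:\{0,1\}^{C_4m}\to\{-1,1\}$ satisfies $|\Ex_p\gamma|\le e^{-m^2}$.
\end{lemma}

\begin{proof}
Let $t=C_2m$, $R=\lceil(2e)^t\rceil$ and $K_0=C_3t$, where $C_3$ is a large integer.
Every point of $\{0,1\}^{K_0}$ has mass at most $a_0=\max(p,1-p)^{K_0}$.
Let $\mathcal L$ be a Hamming layer of largest mass, and let $a\le a_0$ be the mass of each of its points.
If $C_3$ is large enough, then for all $m\ge1$,
\[
(2R+1)a_0\le\frac1{K_0+1}\le\mu_p(\mathcal L)<\frac12 .
\]
Reserve disjoint sets $V_+,V_-\subset\mathcal L$ of $R$ points each.
The unreserved points of $\mathcal L$ have total mass at least $a_0$.

Start with $V=V_+$.
Add points outside $\mathcal L$ one at a time, stopping just before the mass of $V$ would exceed $1/2$.
The deficit $1/2-\mu_p(V)$ is then less than $a_0$.
Continue in the same way with the unreserved points of $\mathcal L$.
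At the end,
\[
V_+\subseteq V,\qquad V\cap V_-=\emptyset,\qquad\mu_p(V)=\tfrac12-a\xi\quad\text{for some }\xi\in[0,1).
\]

Take $\psi$ from Lemma~\ref{lem:inhom} for this $\xi$.
Using $z^j=z^j\{z+(1-z)\}^{t-j}$, write $\psi=\sum_{i=0}^tc_iz^i(1-z)^{t-i}$ with integers $|c_i|\le2^t\|\psi\|_1\le R$.
Modify the set $V\times\{0,1\}^t$ as follows.
If $c_i>0$, add $c_i$ points of the form $(v,1^i0^{t-i})$ with $v\in V_-$.
If $c_i<0$, remove $|c_i|$ such points with $v\in V_+$.
The resulting set has mass $1/2+a\{\psi(p)-\xi\}$.
Let $\gamma$ equal $1$ on this set and $-1$ elsewhere, and put $C_4=(C_3+1)C_2$.
\end{proof}

We now prove the theorem.
Take $m=\lceil\sqrt{\log n}\rceil$, so that $|\Ex_p\gamma|\le1/n$.
Let $D=\lfloor k/(C_4m)\rfloor$, which is at least $1$ if $c$ is small enough.
Define $g=(1+\gamma_1\cdots\gamma_D)/2$, where the $\gamma_i$ are copies of $\gamma$ on disjoint blocks.
Its mean lies in $[1/4,3/4]$.

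Split each $\gamma_i$ into its mean and its centered part.
The product expands into $2^D$ orthogonal terms.
A term with $j$ centered factors has no Fourier coefficients of degree below $j$, and its squared norm is at most $n^{-2(D-j)}$.
With $d=\lfloor D/2\rfloor$, the weight of $g$ on degrees $1,\dots,d$ is therefore at most $\eta^2=(2/n)^D$.
Moreover, $k\le\sqrt n$ gives $(n/k)^{d+1}\ge n^{D/4}$.

For $n$ larger than an absolute constant, Lemma~\ref{lem:sq} applies with $Q=n^{D/13}$.
Since $D\ge k/(4C_4\sqrt{\log n})$, we have $Q\ge\exp\{k\sqrt{\log n}/(52C_4)\}$. \qed

\subsection{Proof of Theorems~\ref{thm:alg} and \ref{thm:dich}}

\begin{lemma}[Correlation immunity of linear order]
\label{lem:immune}
Let $p_1,\dots,p_E\in(0,1)$ be algebraic.
There is a constant $C_5$ such that for every integer $d\ge1$, some Boolean function $g$ of at most $C_5d$ variables has the following property.
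Under every $\mu_{p_e}$, its mean lies in $[1/4,3/4]$ and its weight on degrees $1,\dots,d$ is zero.
\end{lemma}

\begin{proof}
The variables are grouped into $K$ pairs.
Under $\mu_{p_e}$, a pair is \emph{discordant}, that is, equal to $01$ or $10$, with probability $\theta_e=2p_e(1-p_e)$.
We construct an acceptance probability $a_w$ that depends on the number $w$ of discordant pairs, and then realize it using the orientations of those pairs.

\emph{Constants.}
The numbers $\omega_e=\theta_e/(1-\theta_e)$ are positive and algebraic.
Fix $P\in\Z[\omega]$ that vanishes at every $\omega_e$ and has $P_0=P(0)\ge1$.
Fix $\varrho\in(0,1)$ such that $1/2\le|P(\omega)/P_0|\le2$ for complex $|\omega|\le\varrho$.
Choose integers $\kappa$ and then $\ell$ such that
\[
\kappa\ge2+\frac{320}\varrho,\qquad\kappa\ge\frac{16}{\min_e\theta_e},\qquad\ell\ge10,\qquad(12\kappa\ell P_0)^2\le2^{\ell-3}.
\]
Given $d$, put
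\[
m=d\deg P,\qquad r=\ell m,\qquad L=2r,\qquad K=\kappa L,\qquad K'=K-1-L .
\]
Then $2K\le C_5d$ for a constant $C_5$.

\emph{Step 1: a multiple of $P^d$ with a gap.}
Let $Y$ be the Taylor polynomial of $(P_0/P)^d$ at zero, truncated to degrees below $m$.
Then
\[
V(\omega):=\{P(\omega)/P_0\}^d\,Y(\omega)=1+\sum_{i=m}^{2m-1}v_i\omega^i .
\]
By Cauchy's estimate, the $j$th coefficient of $Y$ has modulus at most $2^d\varrho^{-j}$.
So $|V|\le2^{2d+1}$ on $|\omega|=\varrho/2$.
Applying Cauchy's estimate again and using $i\ge d$ gives $|v_i|\le(16/\varrho)^i$.

The polynomial $P(P_0\zeta)/P_0$ has integer coefficients and constant term $1$, so its reciprocal is a power series over $\Z$.
Hence $V(P_0\zeta)\in\Z[\zeta]$, that is, $P_0^iv_i\in\Z$.

\emph{Step 2: the acceptance probabilities.}
For $i\le2m\le L$, let
\[
R_i=\frac{\binom{K-1}{L}}{\binom{K-1}{L+i}}=\frac{\binom{L+i}{i}}{\binom{K'}{i}}=\prod_{j=1}^i\frac{L+j}{K-L-j}\le\Big(\frac2{\kappa-2}\Big)^i .
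\]
Thus $|v_i|R_i\le10^{-i}$.

Put $D_0=P_0^{2m}\binom{K'}{2m}\lcm(1,\dots,2m)$.
The identity $\binom{K'}{2m}\binom{2m}{i}=\binom{K'}{i}\binom{K'-i}{2m-i}$ shows that $\binom{K'}{i}$ divides $\binom{K'}{2m}\binom{2m}{i}$.
By Legendre's formula, every prime power dividing $\binom{2m}{i}$ is at most $2m$, so $\binom{2m}{i}$ divides $\lcm(1,\dots,2m)$.
Therefore $D_0v_iR_i\in\Z$.
Using $\binom{K'}{2m}\le(3\kappa\ell)^{2m}$ and the classical bound $\lcm(1,\dots,N)\le3^N$ \cite{Han72}, we get
\[
D_0\le(12\kappa\ell P_0)^{2m}\le2^{r}/8 .
\]
We can thus choose $\beta\in[3/8,1/2]$ that is an integer multiple of $D_0/2^r$.

Define $\beta_L=\beta$, $\beta_{L+i}=\beta v_iR_i$ for $m\le i<2m$, and $\beta_j=0$ for all other $j$.
For $0\le w\le K$, let $a_w=\sum_{j<w}\beta_j$.
Since $\sum_{i\ge1}10^{-i}=1/9$,
\[
2^ra_w\in\Z,\qquad a_w=0\ \text{ for }w\le L,\qquad a_w\in[1/3,5/9]\ \text{ for }w>L .
\]

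\emph{Step 3: flatness.}
Let $\Theta$ be the bias profile of the symmetric function $u\mapsto a_{|u|}$ on $\{0,1\}^K$.
Differentiation gives
\[
\begin{aligned}
\Theta'(\theta)&=K\sum_{j=0}^{K-1}\beta_j\binom{K-1}{j}\theta^j(1-\theta)^{K-1-j}\\
&=K\beta\binom{K-1}{L}\theta^L(1-\theta)^{K'}\,V\Big(\frac\theta{1-\theta}\Big).
\end{aligned}
\]
Since $P^d$ divides $V$, we have $\Theta^{(j)}(\theta_e)=0$ for $1\le j\le d$.
By Eq.\eqref{eq:score}, the Fourier coefficients of $a_{|u|}$ of degree $j$ under $\mu_{\theta_e}$ sum to zero.
They are equal by symmetry, so they all vanish.
Hence
\begin{equation}
\label{eq:flat}
\Ex_{\theta_e}[\,a_{|u|}\mid u_J\,]=\Theta(\theta_e)\qquad\text{whenever }|J|\le d .
\end{equation}
Also $K\theta_e\ge16L$, so Chebyshev's inequality gives $\mu_{\theta_e}(|u|\le L)\le4/(K\theta_e)\le1/4$.
Thus $\Theta(\theta_e)\in[1/4,5/9]$.

\emph{Step 4: a Boolean realization.}
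We have $d\le L/20$, so a Hamming ball of radius $d$ in $\mathbb F_2^L$ has at most $2^{0.29L}$ points.
Since $2^r\,2^{0.29L}\,2^{-L}<1$, a union bound shows that there is an $r\times L$ matrix $\Gamma$ over $\mathbb F_2$ in which every nontrivial combination of rows has weight greater than $d$.
Deleting any $d$ or fewer columns of $\Gamma$ leaves rank $r$.
So if $o\in\mathbb F_2^L$ is uniform, then $\Gamma o$ is uniform even after conditioning on at most $d$ bits of $o$.

Given an input, let $w$ be its number of discordant pairs.
If $w\le L$, set $g=0$.
Otherwise, let $o$ list the first bits of the first $L$ discordant pairs, read $\Gamma o$ as an integer in $[0,2^r)$, and set $g=\mathbf 1\{\Gamma o<2^ra_w\}$.

The \emph{pattern} of an input records, for each pair, whether it is $00$, $11$ or discordant.
Under any bias, given the pattern, the first bits of the discordant pairs are independent and uniform.
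Let $J$ be a set of at most $d$ pairs.
Conditioning also on the values of these pairs fixes at most $d$ bits of $o$, so the conditional mean of $g$ is $a_w$.
Given only the pairs in $J$, the other pairs are discordant independently with probability $\theta_e$.
By Eq.\eqref{eq:flat}, the conditional mean of $g$ given the pairs in $J$ is the constant $\Theta(\theta_e)$.
Any $d$ variables lie in at most $d$ pairs, and the lemma follows.
\end{proof}

For $k\ge C_5$, take $d=\lfloor k/C_5\rfloor$ in Lemma~\ref{lem:immune}.
Since $(n/k)^{d+1}\ge n^{(d+1)/2}$, Lemma~\ref{lem:sq} applies for large $n$ with $\eta=0$ and $Q=n^{(d+1)/7}\ge n^{k/(7C_5)}$.
This proves Theorem~\ref{thm:alg}, and with it the necessity part of Theorem~\ref{thm:dich}.
For sufficiency, run Algorithm~\ref{alg:main} on a transcendental bias and apply Theorem~\ref{thm:main} and Proposition~\ref{prop:index}(b).
The output equals $f$, so it is correct in every environment. \qed

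\subsection{Proof of Proposition~\ref{prop:tight}}

Let $K=4E$, and define $\gamma(x)=\operatorname{Re}\{(1-\mathrm i)\,\mathrm i^{|x|}\}\in\{-1,1\}$ on $\{0,1\}^K$, where $\mathrm i=\sqrt{-1}$.
For $q\in(0,1)$, put $\phi=\arctan\{q/(1-q)\}$.
Then
\[
\Ex_q\gamma=\operatorname{Re}\{(1-\mathrm i)(1-q+\mathrm iq)^K\}=\sqrt2\,|1-q+\mathrm iq|^K\cos(K\phi-\pi/4).
\]
The cosine has exactly $E$ zeros with $\phi\in[\pi/8,3\pi/8)$, spaced $\pi/K$ apart.
Since $q=\{1+\tan(\phi-\pi/4)\}/2$, the corresponding biases lie in $[1/4,3/4]$.
Since $dq/d\phi\ge1/2$, they are at least $\pi/(8E)\ge1/(3E)$ apart.

Let $D=\lfloor k/K\rfloor\ge k/(8E)$, and define $g=(1+\gamma_1\cdots\gamma_D)/2$ on disjoint blocks.
Under each of the $E$ biases, $g$ has mean $1/2$ and zero weight on degrees $1,\dots,D-1$.
Lemma~\ref{lem:sq} applies with $d=D-1$, $\eta=0$ and $Q=n^{D/7}\ge n^{k/(56E)}$. \qed

\end{document}
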